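\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Polynomial growth for the cubic NLS]{Polynomial growth of Sobolev norms for the cubic nonlinear Schr\"odinger equation (NLS) on $\R\times\T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic NLS with one unbounded and two periodic directions. For every $s>1$ we prove that a dense set of data in $H^s$ gives rise to solutions whose $H^s$ norm grows at least like a fixed power of time. For generic data the same growth occurs along a sequence of times. On $\T^2$, our construction takes an arbitrarily small $H^s$ norm to an arbitrarily large one in polynomial time.
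\end{abstract}

\maketitle

\section{Introduction}

Our subject is the defocusing cubic nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u=u|u|^2,\qquad u(0)=u_0,
\end{equation}
for a complex valued function $u(t,x,y)$, with $x\in\R$ and $y\in\T^2=(\R/2\pi\Z)^2$. Mass and energy control the $H^1$ norm of a solution. We ask how fast the higher Sobolev norms can grow, that is, how fast energy can move to high frequencies. To keep track of both regularity and localization we use the norms
\[
\|u\|_{H^{s,\sigma}}^2=\|u\|_{H^s}^2+\|\langle x\rangle^\sigma u\|_{L^2}^2 .
\]

When there is no $y$ variable, small localized solutions obey modified scattering \cite{HN}. Ifrim and Tataru \cite{IT} proved this for data of size $\epsilon$ in $H^{0,1}$ by testing with wave packets. This reduces the dynamics to an ODE in the time $\log t$, and gives energy bounds of the form $\epsilon(1+t)^{C\epsilon^2}$. They point out that any weight $\sigma>\frac12$ is enough for their method. Later they obtained global bounds with no localization at all \cite{IT2}, for a large class of defocusing cubic flows on the line.

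When there is no $x$ variable, Bourgain \cite{B} asked whether the $H^s$ norm of a solution can be unbounded for $s>1$, and conjectured that any growth is slower than every power of $t$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} found solutions on $\T^2$ whose $H^s$ norm starts arbitrarily small and becomes arbitrarily large. Guardia and Kaloshin \cite{GK} obtained a large \emph{ratio} of the final to the initial norm in a time which is polynomial in this ratio. If the initial $H^s$ norm is also required to be small, their time bound is no longer polynomial.

The two theories meet in the work of Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}. They proved modified scattering for small localized solutions of \eqref{nls}, where the asymptotic ODE is now the resonant system of $\T^2$. For integers $s\geq 30$ they deduced that some solutions satisfy
\[
\|u(t_n)\|_{H^s}\geq \exp\big(c(\log\log t_n)^{\frac12}\big)
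\]
along a sequence $t_n\to\infty$. Much faster growth occurs in some other models, such as the cubic Szeg\H{o} equation \cite{GG}. To our knowledge, however, no solution of \eqref{nls} was known to grow like a power of time.

Here we show that once localization is dropped, such growth is the generic behavior.

\begin{theorem}\label{main}
Let $s>1$ and $0\leq\sigma<\frac12$. There exists $\gamma>0$ with the following properties.

a) (Polynomial growth) For a dense set of data $u_0\in H^s(\R\times\T^2)$, the solution to \eqref{nls} satisfies
\begin{equation}\label{growth}
\lim_{t\to\infty}t^{-\gamma}\|u(t)\|_{H^s}=\infty .
\end{equation}
The data for which this holds with $\limsup$ in place of $\lim$ form a dense $G_\delta$ set.

b) (Norm explosion in polynomial time) For every large $T$ there is a solution to \eqref{nls} with $u_0\in C_c^\infty(\R\times\T^2)$ such that
\begin{equation}\label{explode}
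\|u_0\|_{H^{s,\sigma}}\leq T^{-\gamma},\qquad \|u(t)\|_{H^s}\geq T^{\gamma}\quad\text{for } T\leq t\leq 2T .
\end{equation}

c) (The torus) For every large $T$ there is a smooth solution to the defocusing cubic NLS on $\T^2$ such that $\|u(0)\|_{H^s}\leq T^{-\gamma}$, and $\|u(t)\|_{H^s}\geq T^\gamma$ for $T\leq t\leq 2T$.
\end{theorem}

The proof uses wave packets which are so long in $x$ that they follow the resonant system on the linear time scale, rather than the logarithmic one. The main task is to build a cascade through $N$ generations of frequencies for which errors are amplified by at most $e^{CN}$. This requires three things.

First, the cascade must take time $O(N)$, whereas the time bound in \cite{GK} is of order $N^2$. As in \cite{CKSTT}, energy moves through resonant rectangles. In our rectangles one vertex lies at low frequency, and we use it as a switch. Its amplitude is prescribed by an auxiliary network of low frequency modes. The idea of assembling a cascade from timed gates is in the spirit of \cite{Tao}.

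Second, the frequencies must have size at most $e^{CN}$, and must create no fast instabilities. We achieve this by a random choice.

Third, the packet has an exponentially large density, which rules out a direct use of Gronwall's inequality. We absorb its effect in a modified energy, using the defocusing sign. A related energy appears in \cite{KM}.

The theorem is proved in the next section. We first deduce it from a statement about the resonant system, Proposition~\ref{cascade}, and then prove that statement.

\begin{remark}
The data in part (a) can be arbitrarily small, while $\gamma$ does not depend on their size. Part (b) shows that on $\R\times\T^2$ no bound $\|u(t)\|_{H^s}\lesssim\epsilon(1+t)^{C\epsilon^2}$ can hold for all data of size $\epsilon$ in $H^{s,\sigma}$ when $\sigma<\frac12$. Our solutions also solve the equation on $\R\times\T^d$ for every $d\geq2$.
\end{remark}

\begin{remark}
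By part (a), the analogue of Bourgain's subpolynomial bound fails on $\R\times\T^2$. We do not settle his questions on $\T^2$ itself, since the passage from (b) to (a) uses translations in $x$. For the same reason, no weighted bound is claimed for the data in (a). The exponent $\gamma$ is small, and we do not try to optimize it.
\end{remark}

\section{Proof of Theorem~\ref{main}}

The measure on $\T^2$ is normalized to have total mass one. Implicit constants depend only on $s$ and $\sigma$.

\subsection{Global well-posedness}

We use the following standard fact, see \cite{B93,ZZ}. On $\T^2$ and on $\R\times\T^2$, for every $s\geq1$, the defocusing cubic NLS is globally well-posed in $H^s$. Higher regularity persists, and the solution map is continuous from $H^s$ to $C([0,T];H^s)$ for every $T$.

We also need the observation that distant solutions do not interact.

\begin{lemma}\label{distant}
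Let $u,v$ be $H^\infty$ solutions to \eqref{nls}, and let $u^{x_0}$ be the solution with data $u(0,x,y)+v(0,x-x_0,y)$. Then, uniformly on bounded time intervals,
\[
\lim_{x_0\to\infty}\|u^{x_0}(t)\|_{H^s}^2=\|u(t)\|_{H^s}^2+\|v(t)\|_{H^s}^2 .
\]
\end{lemma}

\begin{proof}
Fix an integer $m\geq\max(s,2)$, so that $H^m$ is an algebra, and let $\tilde v$ be the translate of $v$. On $[0,T]$ the orbits of $u$ and $v$ are compact in $H^m$. They can therefore be uniformly approximated by functions with a fixed compact support. It follows that $\langle u,\tilde v\rangle_{H^s}\to0$ uniformly, and that $u+\tilde v$ solves \eqref{nls} with an error which tends to zero in $C([0,T];H^m)$. Gronwall's inequality and a continuity argument give $u^{x_0}-u-\tilde v\to0$ in the same space.
\end{proof}

\subsection{Wave packets and the resonant equation}

For $k,p,p'\in\Z^2$ we always write
\begin{equation}\label{omega}
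k'=p+p'-k,\qquad \omega=|k|^2+|k'|^2-|p|^2-|p'|^2=2(k-p)\cdot(k-p').
\end{equation}
If $p,p'\neq k$, then $\omega=0$ means that $k,p,k',p'$ are the consecutive vertices of a nondegenerate rectangle. We call a finite set $\Lambda\subset\Z^2$ \emph{closed} if, whenever it contains three vertices of a rectangle, it contains the fourth. For such a set, and for any $k\in\Z^2$, let
\[
\Gamma_k=(\Lambda\setminus\{k\})^2,\qquad
\Gamma_k^0=\begin{cases}\{(p,p')\in\Gamma_k:\ \omega=0\},&k\in\Lambda,\\ \emptyset,&k\notin\Lambda,\end{cases}
\qquad \Gamma_k^1=\Gamma_k\setminus\Gamma_k^0 .
\]
A pair $(p,p')$ belongs to $\Gamma_k^j$ if and only if it belongs to $\Gamma_{k'}^j$. After a common phase is removed, the resonant equation on $\Lambda$ is
\begin{equation}\label{res}
i\dot a_k=-|a_k|^2a_k+\sum_{(p,p')\in\Gamma_k^0}a_p\bar a_{k'}a_{p'},\qquad k\in\Lambda .
\end{equation}
It conserves $\rho=\sum|a_k|^2$, so its solutions are global.

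From now on $N$ is a large integer. The letter $\Pi$ denotes a quantity of the form $e^{CN}$, where $C$ depends only on $s$ and may change from line to line.

\begin{proposition}\label{cascade}
Let $\delta=(s-1)/8$, and fix an integer $K>2/(s-1)$. For every large multiple $N$ of $K$ there exist a closed set $\Lambda\subset\{|k|\leq\Pi\}$, a point $k_*\in\Lambda$, a number $Q\geq1$ and a solution $a(\tau)$ to \eqref{res} with the following properties.

(i) The data $a(0)$ is supported in $\{|k|\leq Q\}$, and
\[
\rho\leq2^{(s-4\delta)N},\qquad |k_*|\gtrsim2^{N/2}Q,\qquad |a_{k_*}(\tau)|\gtrsim1\quad\text{for }N\leq\tau\leq2N .
\]

(ii) The amplitudes $\alpha_p=\sup_{[0,2N]}|a_p|$ satisfy $\alpha_p\lesssim1$, and for all $f_k\geq0$ we have
\begin{equation}\label{schur0}
\sum_k\sum_{(p,p')\in\Gamma_k^0}\alpha_p\alpha_{p'}f_kf_{k'}\lesssim\sum_kf_k^2 .
\end{equation}

(iii) For all $k\in\Z^2$ and all $\mu\geq0$ we have
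\begin{equation}\label{schur1}
\sum_{(p,p')\in\Gamma_k^1}\langle\omega+\mu\rangle^{-1}\lesssim1 .
\end{equation}
\end{proposition}

The proof is given in the last two subsections. Here we turn $a$ into a solution of the rescaled equation
\begin{equation}\label{nls-h}
iU_\tau+U_{XX}+h^{-1}\Delta_yU=U|U|^2,\qquad 0\leq\tau\leq2N .
\end{equation}
The length $\ell$ of the packet and the parameter $h$ satisfy
\begin{equation}\label{ell}
\ell=e^{C_0N},\qquad 0<h\leq\ell^{-2}.
\end{equation}
Finitely many quantities $\Pi$ occur below, and none of them depends on $C_0$. We take $C_0$ so large that all of them are at most $\ell^{1/4}$.

Fix a smooth function $\chi:\R\to[0,1]$ which is supported in $[-2,2]$ and equals one on $[-1,1]$. With $\chi$ evaluated at $X/\ell$, we define the wave packet
\[
\Phi_0=\sum_{k\in\Lambda}A_k(\tau,X)e^{ik\cdot y-i|k|^2\tau/h},\qquad A_k=\chi\, e^{-2i\rho\chi^2\tau}a_k(\chi^2\tau).
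\]
Note that $|A_k|\leq\alpha_k$. In the expansion of $\Phi_0|\Phi_0|^2$, the terms with $k\in\{p,p'\}$ contribute $(2\rho\chi^2-|A_k|^2)A_k$ at frequency $k$. As $\Lambda$ is closed, the other terms with $\omega=0$ are those in \eqref{res}. The terms with $\omega\neq0$ are removed by the correction
\[
\Phi=\Phi_0-h\sum_{\substack{p,k',p'\in\Lambda\\ \omega\neq0}}\omega^{-1}A_p\bar A_{k'}A_{p'}\,e^{ik\cdot y+i(\omega-|k|^2)\tau/h}.
\]
Thus we have
\begin{equation}\label{Phi-eq}
i\Phi_\tau+h^{-1}\Delta_y\Phi=\Phi|\Phi|^2+\mathcal R,
\end{equation}
where, for $j\leq3$ and $|\beta|\leq2$,
\begin{equation}\label{Phi-bd}
|\partial_X^j\partial_y^\beta\Phi|\leq\Pi\ell^{-j},\qquad
|\partial_X^j\partial_y^\beta(\Phi-\Phi_0)|+|\partial_X^j\partial_y^\beta\mathcal R|\leq\Pi h .
\end{equation}
Indeed, all the sums have at most $\Pi$ terms, and the derivatives of $a$ of bounded order are at most $\Pi$ by \eqref{res}. These functions are all supported in $|X|\leq2\ell$.

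We estimate the linearized equation in the algebra $Y=H^1_X(\R;H^2_y(\T^2))$.

\begin{lemma}\label{linear}
On $[0,2N]$, the solutions to
\begin{equation}\label{lin}
iw_\tau+w_{XX}+h^{-1}\Delta_yw=2|\Phi|^2w+\Phi^2\bar w+F
\end{equation}
satisfy $\|w\|_{L^\infty Y}\leq\Pi\,(\|w(0)\|_Y+\|F\|_{L^1Y})$.
\end{lemma}

\begin{proof}
It is enough to show that for $F=0$ the forward evolution between any two times has norm at most $\Pi$ in $H^1_XL^2_y$. Indeed, $\partial_y^\beta w$ solves the same equation, with an additional source whose $H^1_XL^2_y$ norm is at most $\Pi\|w\|_{H^1_XH_y^{|\beta|-1}}$. We may then apply Duhamel's formula successively for $|\beta|=0,1,2$. By density we may assume that $w$ is an $H^\infty$ solution.

\medskip
\textit{The modified energy:} Write $\langle f,g\rangle=\int f\bar g\,dy$, and set
\[
\nu=\Re\langle w,\Phi\rangle,\qquad \theta=\big(1+\sup_{\tau,X}\|\Phi\|_{L^2_y}\big)^{-1},\qquad
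E=\|w_X\|_{L^2}^2+4\|\nu\|_{L^2}^2+\theta^2\|w\|_{L^2}^2 .
\]
Then $E$ and $\|w\|^2_{H^1_XL^2_y}$ are comparable up to factors of $\Pi$. The real potential $2|\Phi|^2$ does not change $L^2$ norms, so by \eqref{Phi-bd}
\[
\frac d{d\tau}\|w\|_{L^2}^2=2\Im\iint\Phi^2\bar w^2,\qquad
\frac d{d\tau}\|w_X\|_{L^2}^2=2\Im\iint\Phi^2\bar w_X^2+O(\Pi\ell^{-1}E).
\]
When $\nu_\tau$ is computed from \eqref{Phi-eq} and \eqref{lin}, the terms containing $\Delta_y$ cancel, and so do the terms which are cubic in $\Phi$. This leaves
\[
\nu_\tau=-\Im\langle w_{XX},\Phi\rangle+\Re\langle w,-i\mathcal R\rangle .
\]
An integration by parts gives
\[
\frac d{d\tau}\|\nu\|_{L^2}^2=2\int\Re\langle w_X,\Phi\rangle\Im\langle w_X,\Phi\rangle\,dX+O(\Pi\ell^{-1}E)
=-\Im\int\langle\Phi,w_X\rangle^2dX+O(\Pi\ell^{-1}E).
\]
We also have $\theta^2\int|\Im\langle\Phi,w\rangle^2|\,dX\leq2\theta\|\nu\|_{L^2}\|w\|_{L^2}\leq E$. Hence, in terms of the form
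\[
\mathcal Q(f)=\int\Big(\int\Phi^2\bar f^2\,dy-2\langle\Phi,f\rangle^2\Big)dX,
\]
we obtain
\begin{equation}\label{dE}
\dot E=2\Im\big(\mathcal Q(w_X)+\theta^2\mathcal Q(w)\big)+O(E).
\end{equation}
In particular $|\dot E|\leq\Pi E$, so $E$ changes by at most a constant factor on any interval of length $2\pi h$.

\medskip
\textit{The average of $\mathcal Q$:} Consider an interval $I=[\tau_0,\tau_0+2\pi h]$. On $I$, the solution $w$ differs from the free wave with the same data at $\tau_0$ by $O(\Pi hE(\tau_0)^{1/2})$ in $H^1_XL^2_y$. Likewise, up to a uniform error $O(\Pi h)$, the function $\Phi$ equals
\[
\sum_{p\in\Lambda}B_p(X)e^{ip\cdot y-i|p|^2(\tau-\tau_0)/h},\qquad B_p=A_p(\tau_0)e^{-i|p|^2\tau_0/h}.
\]
Making these two replacements changes the right side of \eqref{dE} by $O(E(\tau_0))$. We claim that afterwards, for every free wave $f$,
\begin{equation}\label{avg}
\Big|\frac1{|I|}\int_I\mathcal Q(f)\,d\tau\Big|\lesssim\|f(\tau_0)\|_{L^2}^2 .
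\end{equation}
Given the claim, \eqref{dE} yields $E(\tau_0+2\pi h)\leq(1+Ch)E(\tau_0)$. Iterating this bound, we see that $E$ grows by at most $e^{CN}$, which proves the lemma.

To prove \eqref{avg} we expand in Fourier series in $y$,
\[
\mathcal Q(f)=-\sum_{p\in\Lambda}\int\Phi_p^2\bar f_p^2\,dX+\sum_k\sum_{(p,p')\in\Gamma_k}\int\Phi_p\Phi_{p'}\bar f_k\bar f_{k'}\,dX .
\]
The first sum is acceptable since $\alpha_p\lesssim1$. From here on $f_k$ stands for $f_k(\tau_0)$. The average of one term of the second sum is a constant multiple of
\begin{equation}\label{term}
\iint\widehat{B_pB_{p'}}(\xi+\xi')\,\overline{\hat f_k(\xi)\hat f_{k'}(\xi')}\;\kappa(\omega+h\xi^2+h\xi'^2)\,d\xi\, d\xi',
\end{equation}
where $\kappa(z)=\frac1{2\pi}\int_0^{2\pi}e^{itz}dt$ satisfies $|\kappa(z)|+|\kappa'(z)|\lesssim\langle z\rangle^{-1}$. Let
\[
m(\xi)=\langle\omega+2h\xi^2\rangle^{-\frac12},\qquad \tilde m(\xi)=\kappa(\omega+2h\xi^2)/m(\xi),
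\]
so that $|\tilde m|\lesssim m\leq1$. Then
\[
|\kappa(\omega+h\xi^2+h\xi'^2)-\tilde m(\xi)m(\xi')|\leq\Pi h^{\frac12}|\xi+\xi'| .
\]
Indeed, the difference vanishes at $\xi'=-\xi$. Its $\xi'$ derivative is at most $\Pi h^{1/2}$, because $\omega\geq-\Pi$, and $|z|\langle c+z^2\rangle^{-1}\leq\Pi$ for all real $z$ when $c\geq-\Pi$.

The function $\xi\,\widehat{B_pB_{p'}}(\xi)$ has $L^1$ norm at most $\Pi$. So replacing $\kappa$ by $\tilde m(\xi)m(\xi')$ in \eqref{term} costs $\Pi h^{1/2}\|f_k\|_{L^2}\|f_{k'}\|_{L^2}$. The sum of these errors over $k,p,p'$ is at most $\Pi h^{1/2}\|f\|_{L^2}^2\leq\|f\|_{L^2}^2$. After the replacement we return to the physical space, and bound \eqref{term} by a constant times
\[
\alpha_p\alpha_{p'}\|m(D_X)f_k\|_{L^2}\|m(D_X)f_{k'}\|_{L^2}.
\]
The sum over $\Gamma^0_k$ is controlled by \eqref{schur0}. By the symmetry between $k$ and $k'$, the sum over $\Gamma_k^1$ is at most a constant times
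\[
\sum_k\int|\hat f_k(\xi)|^2\sum_{(p,p')\in\Gamma_k^1}\langle\omega+2h\xi^2\rangle^{-1}d\xi,
\]
which is controlled by \eqref{schur1}. This proves \eqref{avg}.
\end{proof}

\begin{lemma}\label{packet}
The solution to \eqref{nls-h} with $U(0)=\Phi_0(0)$ satisfies $\|U-\Phi_0\|_{L^2}\leq\ell^{-1}$ on $[0,2N]$.
\end{lemma}

\begin{proof}
The difference $w=U-\Phi$ solves \eqref{lin} with
\[
F=\mathcal R_1+2\Phi|w|^2+\bar\Phi w^2+w|w|^2,\qquad \mathcal R_1=-\mathcal R-\Phi_{XX}.
\]
By \eqref{ell} and \eqref{Phi-bd}, both $\mathcal R_1$ and $\Phi-\Phi_0$ have size at most $\Pi\ell^{-3/2}$ in $Y$. By Lemma~\ref{linear}, the continuous function $W(\tau)=\sup_{[0,\tau]}\|w\|_Y$ therefore satisfies
\[
W\leq\Pi\ell^{-\frac32}+\Pi(W^2+W^3),\qquad W(0)\leq\Pi\ell^{-\frac32}.
\]
A continuity argument gives $W\leq2\Pi\ell^{-3/2}$, and the lemma follows.
\end{proof}

Both lemmas also hold on $\T^2$, with the variable $X$ deleted and with $Y=H^2(\T^2)$. In the proofs one takes $\chi=1$, drops all $X$ derivatives and integrals, and sets $\xi=\xi'=0$.

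\subsection{Proof of the growth results}

We decrease $\gamma$ whenever necessary.

\medskip
\textit{Part (b):} Let $N$ be the largest multiple of $K$ below $c\log T$, and set $\epsilon=(N/T)^{1/2}$. If $c>0$ is small enough, then $\epsilon^{1-2\sigma}\leq\ell^{-4}$. Let $\lambda$ be the smallest positive integer for which
\[
J:=\epsilon\ell\,2^{sN}(\lambda Q)^{2s}\geq2^{2\delta N}.
\]
This inequality fails for $\lambda=1$, because $2^{sN}Q^{2s}\leq\Pi\leq\ell$. Hence $J\approx2^{2\delta N}$. The parameter $h=\epsilon^2/\lambda^2$ satisfies \eqref{ell}. With $U$ as in Lemma~\ref{packet}, the function
\[
u(t,x,y)=\epsilon\,U(\epsilon^2t,\epsilon x,\lambda y)
\]
solves \eqref{nls}, with data $u_0=\epsilon\chi(\epsilon x/\ell)\sum a_k(0)e^{i\lambda k\cdot y}$. By Proposition~\ref{cascade}(i),
\[
\|u_0\|_{H^s}^2\lesssim\epsilon\ell\rho(\lambda Q)^{2s}\lesssim2^{-2\delta N},\qquad
\|\langle x\rangle^\sigma u_0\|_{L^2}^2\lesssim\epsilon\ell\rho(\ell/\epsilon)^{2\sigma}\leq\ell^{-1}.
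\]
The interval $T\leq t\leq2T$ corresponds to $N\leq\tau\leq2N$. There, by Lemma~\ref{packet}, the $k_*$ mode of $U$ has $L^2$ norm $\gtrsim\ell^{1/2}$. Therefore
\[
\|u(t)\|_{H^s}^2\gtrsim\epsilon\ell(\lambda|k_*|)^{2s}\gtrsim J\geq2^{2\delta N}.
\]
Since $N\approx\log T$, this proves \eqref{explode}.

\medskip
\textit{Part (c):} We take $u=\epsilon U(\epsilon^2t,\lambda y)$ and repeat the $H^s$ computations, with $\epsilon^2$ in place of the factor $\epsilon\ell$.

\medskip
\textit{Part (a):} Let $v_n$ be the solution from part (b) with $T=2^n$. Take any $f\in H^\infty$ and a large $n_0$, and let $u^{(n_0-1)}$ be the solution with data $f$. For $n\geq n_0$, let $u^{(n)}$ be the solution with data $u^{(n-1)}(0)+v_n(0,x-x_n,y)$. By Lemma~\ref{distant} we can choose $x_n$ so that
\[
\|u^{(n)}(t)\|_{H^s}^2\geq\|u^{(n-1)}(t)\|_{H^s}^2+\|v_n(t)\|_{H^s}^2-2^{-n},\qquad 0\leq t\leq2^{n+1}.
\]
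The data $u^{(n)}(0)$ converge in $H^s$ to some $u_0$, with $\|u_0-f\|_{H^s}\lesssim2^{-\gamma n_0}$. By continuous dependence, the corresponding solution satisfies
\[
\|u(t)\|_{H^s}^2\geq2^{2\gamma n}-1,\qquad 2^n\leq t\leq2^{n+1},\quad n\geq n_0 .
\]
After halving $\gamma$ we obtain \eqref{growth} for a dense set of data. Finally, the data for which the $\limsup$ is infinite form the set
\[
\bigcap_{n\geq1}\ \bigcup_{t\geq n}\{u_0:\ \|u(t)\|_{H^s}>nt^\gamma\},
\]
which is a $G_\delta$. It remains to prove Proposition~\ref{cascade}.

\subsection{The frequency set}

We identify $\R^2$ with $\C$, and fix
\[
\Omega=N^7,\qquad L=N^{12},\qquad M=N^{46},\qquad
n_j=\begin{cases}2,&K\mid j,\\1,&\text{otherwise}.\end{cases}
\]
The points of $\Lambda$ are first defined as polynomials in a collection of free variables.

\medskip
\textit{Nodes and gates:} There is a single node $k_*$ of level $N$, which is a free complex variable. To each node $c$ of level $j\geq1$ we attach $n_j$ new free complex variables $o$, called gates of level $j$. Each of them produces two nodes of level $j-1$, namely
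\begin{equation}\label{nodes}
c+\frac{1\pm i}2(o-c).
\end{equation}
Together with $c$ and $o$, these form a square with diagonal $[c,o]$.

\medskip
\textit{Rings:} Each gate belongs to its own ring. This is a graph with layers indexed by $r\in\Z/L\Z$, where layer $r$ has $M_r$ vertices. Layer $0$ consists of the gate, so $M_0=1$. Every other layer consists of $M_r=M$ new free complex variables. Any two vertices in consecutive layers are joined by an edge.

\medskip
\textit{Pumps:} Let $e$ be an edge from $v$ in layer $r-1$ to $v'$ in layer $r$, and let $d_e=v'-v$. With a new free real variable $t_e$, we define the two pumps
\[
v_e=v+it_ed_e,\qquad v'_e=v'+it_ed_e .
\]
Then $v,v',v'_e,v_e$ form a rectangle.

\medskip
We call these squares and rectangles \emph{marked}. The set $\Lambda$ consists of all nodes, ring vertices and pumps. There are $2^{N+N/K}$ nodes of level $0$, so the number $H$ of points of $\Lambda$ satisfies
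\begin{equation}\label{card}
2^N\leq H\leq N^C2^{N+N/K}.
\end{equation}

\begin{lemma}\label{set}
The variables can be chosen so that the points of $\Lambda$ are distinct elements of $\Z^2$ of size at most $\Pi$, and the following hold.
\begin{itemize}
\item Any three points which form a right triangle belong to one marked rectangle. Thus $\Lambda$ is closed, and it contains only the marked rectangles.
\item For some $Q\geq1$, the ring vertices, the pumps and the nodes of level $0$ have size at most $Q$, while $|k_*|\gtrsim2^{N/2}Q$.
\item The bound \eqref{schur1} holds.
\end{itemize}
\end{lemma}

\begin{proof}
We order the variables as follows: first $k_*$, then the ring vertices by decreasing level of their gate, and last the $t_e$.

\medskip
\textit{Polynomial identities:} We begin by finding the relations which hold identically in the variables. Nodes and ring vertices are complex linear forms, and we call them \emph{linear} points. A linear point is determined by its last variable and the coefficient of that variable. It follows that all points of $\Lambda$ are distinct as polynomials. Two different edges are never identically parallel or perpendicular, since one has an endpoint which is free of the other. If two nonzero complex linear forms are identically parallel, or perpendicular, then their quotient is a real, respectively imaginary, constant.

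(1) \emph{Three distinct linear points which satisfy an affine relation with constant complex coefficients lie in one marked square.} The last variable which occurs in any of them must occur in at least two. So it is a gate $o$, attached to a node $c$, and these two points are among $o$ and the nodes \eqref{nodes}. The third point then has the form $c+z(o-c)$. It equals $c$ if $z=0$, and otherwise its last variable is also $o$.

(2) \emph{If $P\neq P'$ and $P-P'$ is parallel to $d_e$, then $P,P'$ are the two endpoints or the two pumps of $e$.} If some $t_f$ occurred in exactly one of $P,P'$, then $d_f$ would be perpendicular to $d_e$, which is impossible. If $t_f$ occurs in both, then $f=e$. Otherwise both points are linear, and $P-P'$ is a constant multiple of $d_e$. One endpoint of $e$ is not a gate, and so occurs in no other linear point. It must be one of $P,P'$, and then the other point is the other endpoint.

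(3) \emph{If $v$ is an endpoint of $e$ and $P-v$ is perpendicular to $d_e$, then $P=v$ or $P=v_e$.} If $P$ is a pump of $f$, then $d_f$ is parallel to $d_e$, so $f=e$ and $P=v_e$. If $P\neq v$ is linear, then (1) places both endpoints of $e$ in one marked square. But a marked square contains only one ring vertex.

(4) \emph{If $P_1,P_2,P_3$ are distinct and $(P_1-P_2)\cdot(P_3-P_2)=0$, then they lie in one marked rectangle.} For linear points this follows from (1). So suppose that some $t_e$ occurs. If it occurs only in $P_2$, or exactly in $P_1$ and $P_3$, then the coefficient of $t_e^2$ is nonzero, which is impossible. If it occurs in $P_1$ and $P_2$, then $P_3$ is an endpoint of $e$ by (3). If it occurs only in $P_1$, then $P_3-P_2$ is parallel to $d_e$, and (2) applies. The remaining cases are symmetric.

(5) \emph{No three distinct points are collinear.} For linear points we use (1). If $t_e$ occurs in two of the points, then the line through them moves with $t_e$, while the third point does not. If it occurs in just one, say $v_e$, then the other two lie on the line $v+i\R d_e$. By (3) both would equal $v$.

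\medskip
\textit{The random choice:} Let $S=H^2$ and $R=H^{10}$. We choose all the real variables independently and uniformly. Each $t_e$ is taken from $\{1,\dots,R\}$. The real and imaginary parts of the complex variables are taken from $2^NS\{1,\dots,R\}$, except that the range of $\Re k_*$ is shifted by $2^NS\lceil2^{N/2}\rceil R^2$.

All points then lie in $S\Z^2$, and have size at most $R^3/10\leq\Pi$. The nodes \eqref{nodes} have size at most $(|c|+|o|)/\sqrt2$. This gives the second assertion of the lemma, with $Q=C2^NSR^2$.

By the Schwartz--Zippel lemma \cite{Sch}, a nonzero polynomial of degree $d$ in our variables vanishes with probability at most $d/R$. Distinctness and the properties (2), (4), (5) hold for the chosen values unless one of $O(H^4)$ nonzero polynomials of degree at most four vanishes. So they hold with probability $1-o(1)$. This gives the first assertion.

\medskip
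\textit{Counting resonances:} Fix $k\in\Z^2$ and $q\in\Z$ with $|k|\leq R^3$ and $|q|\leq8R^6$. We reveal the variables in order, each complex variable in a single step. Each step determines at most three new points. For each pair $(p,p')$ which is completed at a given step, we view $\omega-q$ as a polynomial of degree at most two in the current variable. Call the step \emph{exceptional} if one of these polynomials is nonconstant and vanishes at the chosen value.

Given the previous steps, this has probability at most $6H/R$. So the probability of thirty or more exceptional steps is at most $(6H^2/R)^{30}\leq R^{-15}$. There are $O(R^{12})$ choices of $(k,q)$. We can therefore fix the variables so that distinctness, (2), (4) and (5) hold, and so that each $(k,q)$ has fewer than thirty exceptional steps.

We claim that for these $(k,q)$,
\begin{equation}\label{count}
\#\{(p,p')\in\Gamma_k:\ \omega=q\}\lesssim1\qquad\text{if }(k,q)\notin\Lambda\times\{0\}.
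\end{equation}
The partners $p'$ of a given $p\neq k$ lie on a line, so by (5) there are at most two. Hence only $O(1)$ of the pairs in \eqref{count} are completed at exceptional steps. For each of the other pairs, $\omega$ is constant in the variable which completes the pair.

This cannot happen for a complex variable. If only one of the two points is new, then $\omega$ is nonconstant because the other point differs from $k$. If both are new, possibly equal, then $\omega$ has a nonzero quadratic part unless they are the two nodes \eqref{nodes}. In that case $\omega=2(k-c)\cdot(k-o)$. This is constant only if $k=c$ and $q=0$, which is excluded.

So the variable is some $t_e$. Only one of the points is new, as otherwise the coefficient of $t_e^2$ is nonzero. Say $p=v_e$, where $v$ is an endpoint of $e$. Then $k-p'$ is parallel to $d_e$. If $k=v$, then by (2) the point $p'$ is the other endpoint of $e$, and $q=0$, which is excluded. Thus $k\neq v$, and $(v,p')$ is another pair counted in \eqref{count}, with one pump fewer. By (2), the direction of $k-p'$ determines $e$, so this replacement is at most two-to-one on unordered pairs. After at most two replacements we reach a pair completed at an exceptional step. This proves \eqref{count}.

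Finally we deduce \eqref{schur1}. As $\Lambda\subset S\Z^2$, for fixed $k$ all the values of $\omega$ are congruent modulo $S$. So at most one value satisfies $|\omega+\mu|<S/2$. If $|k|>R^3$ there is no such value, since then $\omega\geq R^6$ and $\mu\geq0$. If $|k|\leq R^3$, this value contributes $O(1)$ by \eqref{count}. All the other pairs together contribute at most $2H^2/S=2$.
\end{proof}

\subsection{The cascade}

We look for a solution to \eqref{res} of the following form. It equals $z_j$ at every node of level $j$. In every ring whose gate has level $j$, it equals $M_r^{-1/2}\zeta^j_r$ on layer $r$. For an edge of such a ring from $v$ in layer $r-1$ to $v'$ in layer $r$, it equals $b^j_r$ at $v_e$ and $\tilde b^j_r$ at $v'_e$.

Only the marked rectangles contribute to \eqref{res}, and each contributes twice. So this form is preserved. The nodes satisfy
\begin{equation}\label{z}
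i\dot z_j=-|z_j|^2z_j+2n_jz_{j-1}^2\,\overline{\zeta_0^j}+2z_{j+1}\bar z_j\,\zeta_0^{j+1},\qquad 0\leq j\leq N,
\end{equation}
where the second term is absent for $j=0$, and the third for $j=N$. In the rings we omit the index $j$, and write $m_r=(M_{r-1}M_r)^{1/2}$ and $\Omega_r=2m_r\tilde b_r\bar b_r$. Then
\begin{equation}\label{ring}
\begin{aligned}
i\dot\zeta_r&=\Omega_r\zeta_{r-1}+\bar\Omega_{r+1}\zeta_{r+1}-M_r^{-1}|\zeta_r|^2\zeta_r+2z_{j-1}^2\bar z_j\,\mathbf 1_{r=0},\\
i\dot b_r&=-|b_r|^2b_r+2m_r^{-1}\zeta_{r-1}\bar\zeta_r\,\tilde b_r,\\
i\dot{\tilde b}_r&=-|\tilde b_r|^2\tilde b_r+2m_r^{-1}\bar\zeta_{r-1}\zeta_r\,b_r .
\end{aligned}
\end{equation}

Each ring carries a pulse, which passes through its gate during the time interval $(j-1,j)$. Fix a nonnegative $g\in C_c^\infty(-1,0)$ with $\int g=\frac12$. Let $\eta>0$ be a small constant, to be chosen below independently of $N$. For $-L/2<r\leq L/2$ we set
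\[
\psi_r(\tau)=\eta^{-1}(-i)^r\,g\Big(\tau-j-\frac r{2\Omega}\Big).
\]
Our initial data depends on one parameter $x_0>0$:
\[
z_0=\eta x_0,\qquad z_1=\dots=z_N=0,\qquad \zeta_r=\psi_r(0),\qquad b_r=\tilde b_r=(\Omega/2m_r)^{\frac12}.
\]

\begin{lemma}\label{gate}
Fix $\eta$ and $B$, and let $N$ be large. Suppose that $\max_j|z_j|\leq B$ on $[0,\tau_*]$, where $\tau_*\leq2N$. Then on this interval, in every ring,
\begin{equation}\label{gate-bd}
|\eta\,\zeta_0^j(\tau)-g(\tau-j)|\leq N^{-2},
\end{equation}
and
\begin{equation}\label{ring-bd}
\|\zeta\|_{\ell^2}^2\lesssim\Omega,\qquad |b_r|^2+|\tilde b_r|^2\leq\Omega M^{-\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\eta$ and $B$. By \eqref{ring}, the quantity $|b_r|^2+|\tilde b_r|^2=\Omega/m_r$ is conserved, and $\|\zeta\|_{\ell^2}$ changes at a bounded rate. Since $m_r\geq M^{1/2}$ and $\|\psi(0)\|_{\ell^2}^2\lesssim\Omega$, we obtain \eqref{ring-bd}. The pump equations now give $|\dot\Omega_r|\lesssim\Omega^2/m_r$, and hence
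\[
|\Omega_r-\Omega|\lesssim N\Omega^2M^{-\frac12}.
\]

Let $(\mathcal H\zeta)_r=\Omega(\zeta_{r-1}+\zeta_{r+1})$. For $\tau\leq2N$, the pulse $\psi$ is supported on $O(\Omega)$ layers, all with $|r|\lesssim N\Omega\ll L$. Taylor's formula gives $i\dot\psi=\mathcal H\psi+O_{\ell^2}(\Omega^{-3/2})$. Therefore
\[
(i\partial_\tau-\mathcal H)(\zeta-\psi)=F(\tau)\mathbf 1_{r=0}+O_{\ell^2}\big(\Omega^{-\frac32}+N\Omega^{\frac52}M^{-\frac12}\big),\qquad F=-|\zeta_0|^2\zeta_0+2z_{j-1}^2\bar z_j .
\]
Under the bootstrap assumption $|\zeta_0-\psi_0|\leq1$, the function $F$ is bounded. Its effect at the gate is governed by the matrix element
\[
(e^{-i\tau\mathcal H})_{00}=\frac1L\sum_{n=1}^Le^{-2i\Omega\tau\cos(2\pi n/L)}=J_0(2\Omega\tau)+O(\Omega\tau/L).
\]
Here we compared a Riemann sum with the integral for the Bessel function $J_0$, which satisfies $|J_0(z)|\lesssim z^{-1/2}$. As $e^{-i\tau\mathcal H}$ is unitary, Duhamel's formula gives
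\[
|\zeta_0-\psi_0|\lesssim(N/\Omega)^{\frac12}+N^2\Omega L^{-1}+N\Omega^{-\frac32}+N^2\Omega^{\frac52}M^{-\frac12}\lesssim N^{-3}.
\]
This closes the bootstrap and proves \eqref{gate-bd}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cascade}]
In terms of $Z_j=z_j/\eta$ and $g_j=\eta\zeta_0^j$, the equation \eqref{z} becomes
\begin{equation}\label{Z}
i\dot Z_j=-\eta^2|Z_j|^2Z_j+2n_jZ_{j-1}^2\bar g_j+2Z_{j+1}\bar Z_jg_{j+1}.
\end{equation}

\medskip
\textit{The model system:} We first drop the $\eta^2$ term, and replace $g_j$ by $g(\tau-j)$. Then only $Z_{j-1}$ and $Z_j$ move during $[j-1,j]$. If they start from $xe^{i\phi}$ and $0$, then $Z_{j-1}=e^{i\phi}V$ and $Z_j=-ie^{2i\phi}W$, where $V,W$ are real and
\[
\dot V=-2gVW,\qquad \dot W=2n_jgV^2,\qquad n_jV^2+W^2=n_jx^2 .
\]
Integrating, we find $|Z_j(j)|=\sqrt{n_j}\,x\tanh(\sqrt{n_j}\,x)$.

Let $G$ be the composition of these maps over a block of $K$ steps, of which only the last has $n_j=2$. During the block all amplitudes are at most $\sqrt2\,x$. Moreover $G(x)/x$ tends to $0$ as $x\to0$, and to $\sqrt2$ as $x\to\infty$. We may therefore fix $0<x_-<x_+$ with
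\begin{equation}\label{cover}
G(x_-)<x_-,\qquad G(x_+)>x_+ .
\end{equation}

\medskip
\textit{Comparison with the model:} For the exact solution let $x_l=|Z_{lK}(lK)|$, where $0\leq l\leq N/K$. These are continuous functions of $x_0$. We claim that if $l<N/K$ and $x_0,\dots,x_l\in[x_-,x_+]$, then
\begin{equation}\label{block}
\max_j|Z_j|<2x_+\ \text{ on }[0,(l+1)K],\qquad |x_{l+1}-G(x_l)|\leq C(\eta^2+N^{-1}).
\end{equation}
Here $C$ is independent of $\eta$, $l$ and $N$. We take $\eta$ small, and then $N$ large.

Indeed, \eqref{gate-bd} holds for as long as $\max|Z_j|\leq2x_+$. By \eqref{Z}, the modulus $|Z_j|$ then changes at the rate $O(N^{-2})$ whenever $g(\tau-j)$ and $g(\tau-j-1)$ both vanish. So it changes by $O(N^{-1})$ in total outside $[j-1,j+1]$. In particular, for $j\geq1$ it is $O(N^{-1})$ up to time $j-1$.

Now consider a block $[l'K,(l'+1)K]$ with $l'\leq l$. On it, the $K+1$ amplitudes $Z_j$ with $l'K\leq j\leq(l'+1)K$ solve the model system with errors $O(\eta^2+N^{-2})$. At the start of the block the first of them has modulus $x_{l'}$, and the others are $O(N^{-1})$. By Gronwall's inequality they stay within $O(\eta^2+N^{-1})$ of the corresponding model solution. Thus all amplitudes are at most $\sqrt2\,x_++O(\eta^2+N^{-1})<2x_+$, and \eqref{block} follows by continuity.

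If all of $x_0,\dots,x_{N/K}$ lie in $[x_-,x_+]$, then the same argument extends the amplitude bound to $[0,2N]$, since no pulse reaches a gate after time $N$. It also gives
\begin{equation}\label{final}
|Z_N(\tau)|\geq x_--O(N^{-1}),\qquad N\leq\tau\leq2N .
\end{equation}

\medskip
\textit{The choice of $x_0$:} Fix $\eta$ so that, for large $N$, the error in \eqref{block} is smaller than both gaps in \eqref{cover}. We construct nested compact intervals $I_l$ such that $x_l$ maps $I_l$ onto $[x_-,x_+]$, starting from $I_0=[x_-,x_+]$. Given $I_l$, the bounds \eqref{cover} and \eqref{block} show that on $I_l$ the function $x_{l+1}$ takes a value below $x_-$ and a value above $x_+$. By continuity it maps some compact subinterval $I_{l+1}$ onto $[x_-,x_+]$. We take any $x_0\in I_{N/K}$.

\medskip
\textit{Conclusion:} For this solution Lemma~\ref{gate} applies on $[0,2N]$, and so $\alpha_p\lesssim1$ for all $p$. Then $\rho\lesssim H$, which gives $\rho\leq2^{(s-4\delta)N}$ by \eqref{card} and the choice of $K$. The rest of (i) follows from Lemma~\ref{set} and \eqref{final}. Part (iii) is contained in Lemma~\ref{set}.

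It remains to check \eqref{schur0}. Each point lies in at most three marked squares, so the contribution of the squares is acceptable. In the rectangle of an edge $e=\{v,v'\}$, a diagonal $\{k,k'\}$ consists of an endpoint $v$ and the pump $v_e'$, and then $\{p,p'\}=\{v',v_e\}$. By \eqref{ring-bd}, the sum of $\alpha_{v'}^2$ over any layer is $O(\Omega)$. Hence for every ring vertex $v$,
\[
\sum_{e\ni v}\alpha_{v'}^2\alpha_{v_e}^2\lesssim\Omega^2M^{-\frac12}\leq1 .
\]
Each pump lies in only one marked rectangle, so the Cauchy--Schwarz inequality gives
\[
\sum_vf_v\sum_{e\ni v}\alpha_{v'}\alpha_{v_e}f_{v'_e}\lesssim\sum_vf_v\Big(\sum_{e\ni v}f_{v'_e}^2\Big)^{\frac12}\leq\sum_kf_k^2 .
\]
This proves the proposition, and with it Theorem~\ref{main}.
\end{proof}

\end{document}
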